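\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[unicode]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spm}{Spm}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\T}{\mathbb{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\Fl}{{\mathscr{F}\!\ell}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
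\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

\begin{document}

\title[Galois representations of overconvergent automorphic forms]{A note on the Sen and Fontaine operators of overconvergent automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Gouv\^ea's conjecture on Hodge-Tate-Sen weights for overconvergent eigenforms, and for cuspidal overconvergent cohomology classes of any degree, in all $p$-adic weights and without a finite slope condition. The Shimura variety is arbitrary, provided that its holomorphic cusp forms of large weight have the expected Galois representations. This covers Hilbert, Siegel and unitary eigenforms. For algebraic weights we also bound the Jordan type of the Fontaine operator.
\end{abstract}

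\maketitle

\section{Introduction}
Gouv\^ea conjectured that the Galois representation of an overconvergent modular eigenform of weight $k$ has Hodge-Tate-Sen weights $0$ and $k-1$. Forms of finite slope lie on the eigencurve, where classical points are dense, so the difficulty is in infinite slope. Pan \cite{Pan20} gave a direct proof of the conjecture for $k\in\Z$, by showing that the Hecke algebra acts locally analytically on overconvergent forms. We extend his theorem to all Shimura varieties, all $p$-adic weights and higher cohomology, and we strengthen its conclusion.

\begin{thm}[Theorem \ref{main}]\label{intro}
Fix any Shimura datum and any prime $p$. Assume that holomorphic cuspidal eigenforms of large weight $\kappa$ have de Rham Galois representations, with Hodge-Tate weights given by affine functions $h_1(\kappa),\dots,h_n(\kappa)$, as in hypothesis {\rm(G)} of Section \ref{HTS}. Let $f$ be an overconvergent eigenform, or an eigenclass in cuspidal overconvergent cohomology of any degree, whose $p$-adic weight has infinitesimal character $\nu$. Then $f$ has an associated semi-simple Galois representation $\rho_f$, and:
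\begin{enumerate}
\item the Hodge-Tate-Sen weights of $\rho_f$ are $h_1(\nu),\dots,h_n(\nu)$;
\item if the weight is algebraic, the Fontaine operator $\Theta$ of $\rho_f$ satisfies
\[\dim\ker\Theta^j\geq n_1+\dots+n_j\quad\text{for all }j.\]
Here $n_1\geq n_2\geq\cdots$ are the sizes of the blocks of $h_i$ that move together when the weight is twisted by automorphic line bundles.
\end{enumerate}
\end{thm}

The Fontaine operator is the nilpotent operator which measures the failure of $\rho_f$ to be de Rham. Hypothesis (G) is known for Hilbert, Siegel and unitary Shimura varieties, see Section \ref{examples}. For instance, the $(2g+1)$-dimensional representation of any overconvergent Siegel eigenform of weight $(k_1,\dots,k_g)$ has Hodge-Tate-Sen weights $0,\pm(k_1-1),\dots,\pm(k_g-g)$. If the weight is algebraic then $\Theta^3=0$, whatever the genus. For unitary groups we get $\Theta^2=0$. Part (2) is empty for modular curves, but in higher rank it is an additional obstruction to overconvergence (Remark \ref{sym}).

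For modular curves, Gouv\^ea's conjecture was first obtained through completed cohomology, by Pan \cite{Pan22} and by Howe \cite{How20}. Howe allows $p$-adic weights, under hypotheses on the weight and the residual representation. In higher rank, the finite slope case of (1) comes from eigenvarieties such as those of \cite{AIP15,BP21}. There are parallel results for locally analytic vectors in completed cohomology \cite{DPS20,IM26,JP26}. The semicontinuity argument behind (2) is in the tradition of \cite{Kis03,BC08,Sha18}.

Our strategy is that of \cite{Pan20}, where its wider applicability is anticipated: extend the Hecke action to an affinoid algebra in which classical points are dense. Three points require different arguments. First, Scholze's fake-Hasse invariants are needed on a general Shimura variety, and we get them from a theorem of Witaszek. Second, the sheaves of $p$-adic weight have infinite rank and do not descend to the minimal compactification. To approximate their sections by classical forms we prove a Grauert-Riemenschneider theorem for Banach sheaves. Third, these sheaves are not defined globally, so we replace Pan's global proof of local analyticity by a local one. We do not treat non-cuspidal cohomology in positive degree, and we prove no converse.

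Section \ref{OAF} contains the definitions. Sections \ref{FH}, \ref{van} and \ref{LA} deal with the three points above. The main theorem is proved in Section \ref{HTS} and made explicit in Section \ref{examples}.

\section{Overconvergent automorphic forms}\label{OAF}
Fix a Shimura datum with group $G$ and dimension $d>0$, a neat tame level $K^p$, and an isomorphism $\Qb\cong\mathbb{C}$. Put $C=\mathbb{C}_p$. We work over a finite extension $E\subset\Qb$ of $\Q_p$ which contains the reflex field and splits $G$, and we enlarge it freely.

As usual, $G^c$ is the quotient of $G$ by the smallest central $\Q$-torus for which the centre of the quotient has the same split rank over $\Q$ and $\mathbb{R}$. Let $\Fl=G^c_E/P$ be the Hodge-Tate flag variety and $M$ the Levi quotient of $P$. Then $\cM_\Fl=G^c_E/R_u(P)$ is an $M$-torsor over $\Fl$.

For $K=K^pK_p$, let $X_K$ be a smooth projective toroidal compactification whose boundary $D$ has strict normal crossings, and let $\pi:X_K\to X_K^*$ be the map to the minimal compactification. We use the same letters for the associated adic spaces. Let $\cM_K\to X_K$ be the canonical extension of the automorphic $M$-torsor. The irreducible representation $L_\kappa$ of $M$ of highest weight $\kappa$ gives a vector bundle $\cV_\kappa$, and $H^0(X_K,\cV_\kappa(-D))$ is the space of holomorphic cusp forms of weight $\kappa$. The line bundle $\omega=\Omega^d_{X_K}(D)$ comes from a character of $M$, also written $\omega$. It is the pull-back of an ample line bundle on $X_K^*$ \cite[Proposition 3.4]{Mum77}. The same character gives the anticanonical bundle $\omega_\Fl$ of $\Fl$, which is ample.

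Let $X_\infty$ be the inverse limit, as a diamond, of the normalizations of $X_{K,C}$ in the Shimura varieties of level $K^pK'_p$, $K'_p\subseteq K_p$. There are a Hodge-Tate period map and an isomorphism of $M$-torsors
\[\pi_\HT:X_\infty\to\Fl,\qquad \cM_K\times_{X_K}X_\infty\cong\pi_\HT^*\cM_\Fl,\]
which are equivariant for the Hecke correspondences away from $p$, acting trivially on $\Fl$ and $\cM_\Fl$. Here we have trivialized $\Z_p(1)$ over $C$. This is due to \cite{Sch15,CS17} in the Hodge type case. In general it follows from \cite{DLLZ23}, see \cite[\S4.4]{BP21} and \cite[Theorem 4.2.1]{RC22}. We will not need $X_\infty$ to be perfectoid.

The phrase ``for $K_p$ small'' allows us to shrink $K_p$, enlarge $E$ and refine the cone decomposition. If $U\subseteq\Fl$ is a quasi-compact open subset, then for $K_p$ small $U_\infty=\pi_\HT^{-1}(U)$ is the preimage of a quasi-compact open subset $U_K\subseteq X_K$.

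\begin{lem}\label{approx}
Let $Y\to X_K$ be a smooth morphism of varieties, $\sigma$ a section of $Y\times_{X_K}X_\infty$ over $U_\infty$, and $O$ an open neighborhood of its image. For $K_p$ small, there is a finite affinoid cover of $U_K$ over whose members $Y$ has sections with pull-back contained in $O$.
\end{lem}

\begin{proof}
Let $x\in U_\infty$, and let $k$ be the union of the residue fields of the images of $x$ at finite levels and over finite extensions of $E$. By the Ax-Sen-Tate theorem, $\sigma(x)$ is a $\widehat k$-point of the fiber $Y_k$. As $k$ is henselian and $Y_k$ is smooth, $Y_k(k)$ is dense in $Y_k(\widehat k)$, so there is a $k$-point in $O$. Local rings of rigid spaces are henselian, so this point extends to a local section at some finite level. Its pull-back lies in $O$ over a neighborhood of $x$, which we may take to be the preimage of an affinoid at finite level. Finally, $U_\infty$ is quasi-compact.
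\end{proof}

\begin{defn}
A \emph{$p$-adic weight} on a quasi-compact open subset $U\subseteq\Fl$ consists of
\begin{itemize}
\item an open affinoid subgroup $M^0\subseteq M$ and a locally trivial reduction $W\subseteq\cM_\Fl|_U$ of the structure group to $M^0$;
\item an $E$-Banach space $B$ with an analytic action of $M^0$, i.e. a continuous coaction $B\to B\hot\cO(M^0)$.
\end{itemize}
Let $Z$ be the centre of the enveloping algebra of $\mathrm{Lie}\,M$, and let $\mathfrak t^*$ be the weight lattice of $M$ tensored with $\Qb$. The weight has \emph{infinitesimal character} $\nu\in\mathfrak t^*$ if $Z$ acts on $B$ by the same scalars as on a module of highest weight $\nu$.
\end{defn}

For $K_p$ small, $\pi_\HT^*W$ descends to an open subset $W_K\subseteq\cM_K$, which is a locally trivial $M^0$-torsor over $U_K$ by Lemma \ref{approx}. Let $\cB$ be the associated sheaf, that is, the sheaf of $M^0$-equivariant analytic functions $W_K\to B$. It is locally isomorphic to $\cO\hot B$.

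\begin{exa}
Take for $W$ the reduction given by an integral model of $\cM_\Fl$, and $B=L_\kappa$. Then $\cB=\cV_\kappa|_{U_K}$. We call such a weight \emph{algebraic}. For $G=\GL_2$ and $U$ a neighborhood of $\infty$, its sections are the overconvergent forms of \cite{Pan20}. If instead $B$ is the analytic induction of a $p$-adic character from a Borel subgroup of $M$, we get the Banach sheaves of \cite{BP21}, which generalize those of \cite{AIP15}. In both cases there is an infinitesimal character.
\end{exa}

Fix a finite set of primes $S\ni p$ outside which $K^p$ is hyperspecial. Let $\T$ be an $\cO_E$-subalgebra of the spherical Hecke algebra away from $S$. It acts by pull-back and trace, compatibly with restriction in $U$, on
\[\varinjlim_{K_p}H^0(U_{K,C},\cB)\qquad\text{and}\qquad\varinjlim_{K_p}H^i(U_{K,C},\cB(-D)),\quad i\geq0.\]
A non-zero eigenvector in one of these spaces, with eigenvalues $\lambda:\T\to\Qb$, is an \emph{overconvergent eigenclass}. No operator at $p$ is involved. The transition maps are injective. This is clear for $H^0$. For the cuspidal groups, write $\cB(-D)=\Omega^d\otimes(\cB\otimes\omega^{-1})$. The second factor is compatible with pull-back, so the trace on $\Omega^d$ gives a retraction.

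\section{Fake-Hasse invariants}\label{FH}
Call $U\subseteq\Fl$ \emph{standard} if
\[U=\{|e_j|\leq|e_0|,\ j=1,\dots,N\}\]
for some $a\geq1$ and sections $e_0,\dots,e_N\in H^0(\Fl,\omega_\Fl^a)$ without common zero. Standard subsets are affinoid and cover $\Fl$. They are stable under intersection, as one sees by multiplying sections. A rational subset of $U$ can be written as $\{|f_i|\leq|g|\}$ with $f_i,g\in H^0(\Fl,\omega_\Fl^{ak})$. It is then cut out in $\Fl$ by
\[|e_jg|,\ |e_0f_i|,\ |p^ce_j^{k+1}|\ \leq\ |e_0g|\]
for $c$ large, so it is standard. Thus the standard subsets form a basis of the topology.

The pull-backs of the $e_j$ to $X_\infty$ commute with $\T$. In the Hodge type case, Scholze \cite[Chapter 4]{Sch15} approximates them by forms of finite level using perfectoidness. (See \cite{Par26} for a recent extension of perfectoidness.) The following substitute works for every Shimura datum.

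\begin{prop}\label{hasse}
For $K_p$ small, there are $b\geq1$ and $s_j\in H^0(X_K^*,\omega^{ab})$ such that $|s_j-e_j^b|\leq|p|\max_i|e_i^b|$ on $X_\infty$, for $j=0,\dots,N$.
\end{prop}

\begin{proof}
By Lemma \ref{approx}, there are a finite affinoid cover $\{Y_\alpha\}$ of $X_K$ and sections $e_{j,\alpha}\in H^0(Y_\alpha,\omega^a)$ with $|e_{j,\alpha}-e_j|\leq|p|\max_i|e_i|$. The $\cO^+$-modules $\sum_j\cO^+e_{j,\alpha}$ glue to an invertible $\cO^+$-module, which is free on each $Y_\alpha$ after refining the cover. By Raynaud's theory, there is a normal projective flat $\cO_E$-model $\mathfrak X$ of $X_K$ such that the $Y_\alpha$ come from an open cover of its formal completion. By normality and GAGA we obtain a line bundle $\cL$ on $\mathfrak X$ with generic fiber $\omega^a$. The $e_{j,\alpha}$ glue to global sections $\bar e_j$ of $\cL/p$, which generate it.

Witaszek \cite[Theorem 1.2]{Wit21} proved that a line bundle on a proper $\cO_E$-scheme is semi-ample if it is so on the generic and special fibers. Hence $\cL^k=\phi^*\cO(1)$ for some $k\geq 1$ and some map $\phi$ to a projective space over $\cO_E$. For $0\leq i<k$ and $m$ large, $H^1(\mathfrak X,\cL^{i+km})=H^0((R^1\phi_*\cL^i)(m))$. As the sheaves $R^1\phi_*\cL^i$ are coherent, a single power $p^c$ kills the torsion of $H^1(\mathfrak X,\cL^m)$ for all $m\geq0$.

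Put $b=p^c$. The $e_{j,\alpha}^b$ glue to a section of $\cL^b/p^{c+1}$, whose coboundary $\delta\in H^1(\mathfrak X,\cL^b)$ is a torsion class. The coboundary of its reduction $\bar e_j^{\,b}\in H^0(\cL^b/p)$ is $p^c\delta=0$. So $\bar e_j^{\,b}$ lifts to $s_j\in H^0(\mathfrak X,\cL^b)$. Finally $H^0(X_K,\omega^{ab})=H^0(X_K^*,\omega^{ab})$, because $X_K^*$ is normal.
\end{proof}

We replace $e_j$ by $e_j^b$ and $a$ by $ab$, which does not change $U$. The $s_j$ have no common zero, so they define a finite map $X_K^*\to\mathbb P^N$. The subset $V^*=\{|s_j|\leq|s_0|\}$ of $X_K^*$ is therefore a Weierstrass affinoid domain in the affine variety $\{s_0\neq0\}$, and
\[V:=U_K=\pi^{-1}(V^*).\]
As a first application, non-cuspidal forms can be made cuspidal by restriction.

\begin{lem}\label{avoid}
There is a standard $U'\subseteq U$ such that $U'_K$ is disjoint from $D$ and meets every connected component of $V$. In particular $H^0(V_C,\cB)$ injects into $H^0(U'_{K,C},\cB(-D))$ for any $p$-adic weight on $U$.
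\end{lem}

\begin{proof}
The functions $s_j/s_0$ define a finite map from the canonical reduction of $V^*$ to affine $N$-space over the residue field. The reduction of each connected component has image of dimension $d$, and the reduction of the boundary has image of dimension $<d$. Choose $\Phi\in\cO_E[x_1,\dots,x_N]$ whose reduction vanishes on the latter image but does not vanish identically on any of the former. Let $U'\subseteq U$ be defined by $|\Phi(e_1/e_0,\dots,e_N/e_0)|\geq1$. Then $U'_K\subseteq V$ is defined by $|\Phi(s_1/s_0,\dots,s_N/s_0)|\geq1$, and has the required properties. As $V$ is smooth, restriction is injective by the identity theorem, and it stays so after applying $\hot C$.
\end{proof}

\section{A vanishing result}\label{van}
We write $B^o$ for the unit ball of a Banach space $B$. The norms of coefficient spaces are taken to have values in $|E|$, so that orthonormal bases exist. A \emph{small Banach sheaf} is a sheaf obtained by gluing copies of $\cO\hot B$, over a finite affinoid cover, along $\cO$-linear automorphisms $g$ with $\|g-1\|\leq|p|$.

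\begin{prop}\label{GR}
Let $\pi:V\to V^*$ be a proper morphism from a smooth rigid space over $E$ of pure dimension $d$ to an affinoid of dimension $d$. Suppose that $\pi$ is an isomorphism outside a Zariski closed subset $\partial\subset V^*$ of dimension $<d$, and that $D=\pi^{-1}(\partial)$ is a strict normal crossings divisor. Then for every small Banach sheaf $\cB$ on $V$,
\[H^i(V,\Omega^d_V\otimes\cB)=0\quad\text{for }i>0.\]
\end{prop}

For Siegel varieties, vanishing of this kind is proved in \cite{AIP15} with explicit boundary charts. The idea of deducing coherent vanishing from $p$-adic Hodge theory and a bound on cohomological dimension comes from Bhatt \cite{Bha20}. See \cite{LP26} for a related use of it with Banach coefficients. We need three known facts.
\begin{enumerate}
\item[(a)] For a smooth affinoid $Y$ over $E$, the pro-\'etale cohomology group $H^q(Y,\widehat\cO(d))$ is naturally isomorphic to $H^0(Y,\Omega_Y^d)$ for $q=d,d+1$, and is zero otherwise \cite[Proposition 6.16, Remark 6.20]{Sch13}.
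\item[(b)] For any affinoid $Y$ over $C$, $H^q(Y_\et,\cO^+/p)$ is almost zero for $q>\dim Y$ \cite[\S1.3, \S1.4]{Zav21}.
\item[(c)] If $H$ is a torsion $\cO_{\Qb}$-module with a discrete semi-linear action of $G_E$, then $p^2$ kills $H^q(G_E,H)$ for $q\geq2$. Indeed, over the cyclotomic $\Z_p$-extension the higher cohomology is killed by $p$ \cite[\S3.2]{Tat67}, and $\Z_p$ has cohomological dimension one.
\end{enumerate}

\begin{proof}
Gluing the \'etale sheaves $\cO^+/p^n\otimes B^o$ gives a sheaf $\overline\cB_n$ on $V_\et$. For a rigid space $Y$ over $V$, and for $j:V\setminus D\to V$ the inclusion, put
\[\cK(Y)=R\varprojlim_nR\Gamma(Y_\et,\overline\cB_n(d)),\qquad \cK_!=R\varprojlim_nR\Gamma(V_\et,j_!j^*\overline\cB_n(d)).\]

First let $Y$ be an open affinoid in $V$, or in an intersection of components of $D$, contained in a member of the gluing cover. We claim that
\begin{equation}\label{local}
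H^q(\cK(Y))[1/p]=\begin{cases}H^0(Y,\Omega_Y^d\otimes\cB|_Y)&q=d,\ d+1,\\0&\text{otherwise.}\end{cases}
\end{equation}
Choose an affinoid perfectoid pro-finite \'etale Galois cover $\widetilde Y\to Y$. Let $C^\bullet$ be the complex of continuous cochains of its Galois group with values in $\widehat\cO(\widetilde Y)(d)$. Since $\cO^+/p^n$ is almost acyclic on $\widetilde Y$, we have $\cK(Y)[1/p]=C^\bullet\hot B$. By (a), the complex $C^\bullet$ of Banach $\cO(Y)$-modules has finitely generated cohomology. Its differentials thus have closed image, and $\hot B$ commutes with its cohomology. This proves \eqref{local}. The isomorphism is given by cup product with sections of $\cB$, so it does not depend on the trivialization.

It follows that $\cK(Y)[1/p]=0$ whenever $Y$ is an intersection of components of $D$, since then $\Omega^d_Y=0$. Resolving $j_!\Z$ by the constant sheaves on $V$ and on these intersections, we get $\cK_![1/p]=\cK(V)[1/p]$.

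Next we bound the cohomology of $\cK_!$. The sheaf $j_!\cO^+/p$ vanishes on the fibers of $\pi$ over $\partial$, and $\pi$ is an isomorphism elsewhere. So $R\Gamma(V_{C,\et},j_!\cO^+/p)$ is the fiber of
\[R\Gamma(V^*_{C,\et},\cO^+/p)\to R\Gamma(\partial_{C,\et},\cO^+/p),\]
and by (b) its cohomology is almost zero in degrees $>d$. As $\cB$ is small, $\overline\cB_n$ is a successive extension of direct sums of copies of $\cO^+/p$. Hence $H^q(V_{C,\et},j_!j^*\overline\cB_n(d))$ is almost zero for $q>d$. Now fix $q>d+1$. By (c) and the Hochschild-Serre spectral sequence, $H^q(V_\et,j_!j^*\overline\cB_n(d))$ is killed by a power $p^c$ independent of $n$. This group contains $H^q(\cK_!)/p^n$, so $p^cH^q(\cK_!)=p^{c+1}H^q(\cK_!)$. The module $p^cH^q(\cK_!)$ is derived $p$-complete, hence zero. We conclude that
\[H^q(\cK(V))[1/p]=0\quad\text{for }q>d+1.\]

Finally, consider the \v Cech spectral sequence of $\cK(-)[1/p]$ for the gluing cover. By \eqref{local} and Tate's acyclicity theorem, $E_2^{i,q}=H^i(V,\Omega_V^d\otimes\cB)$ for $q=d,d+1$, and the other rows vanish. If $i$ is the largest integer for which this group is non-zero, then $E_2^{i,d+1}$ survives to $E_\infty$. Hence $i=0$.
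\end{proof}

\section{Locally analytic action}\label{LA}
Following \cite{Pan20}, the action of $\T$ on a Banach space $\cS$ with $\T$-stable unit ball is called \emph{locally analytic} if $\T$ has finite image in $\End(\cS^o/p^n)$ for every $n$.

Choose a reductive $\cO_E$-model of $M$. For $r\geq1$, let $M_r$ be the affinoid group of elements congruent to $1$ modulo $p^r$. It is a polydisc. An analytic Banach representation $B$ of $M_r$ is \emph{integral} if the coaction maps $B^o$ to $B^o\hot\cO^+(M_r)$. In that case $M_r$ acts by isometries, and $M_{r+n}$ acts trivially modulo $p^n$. Every analytic representation of $M^0$ is integral for $r$ large. The right regular representation $\cO(M_r)$ is integral. Integrality is preserved by closed subrepresentations, Banach direct sums and twists by algebraic characters.

In this section we fix a standard subset $U$, a section $\sigma$ of $\cM_\Fl$ over $U$, and $r\geq1$. We take $K_p$ so small that the $s_j$ of Section \ref{FH} exist and that $\sigma M_{r+1}$ descends to a locally trivial torsor on $V=U_K$. Every integral representation $B$ of $M_r$ then gives a small Banach sheaf $\cB$ on $V$. Proposition \ref{GR}, applied to $\cB\otimes\omega^{-1}$, shows that
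\begin{equation}\label{acyclic}
H^i(V,\cB(-D))=0\quad\text{for }i>0.
\end{equation}

Let $\Lambda$ be a set of dominant weights of $M$. Let $A_\Lambda\subseteq\cO(M)$ be the sum of the $L_\kappa$-isotypic components for $\kappa\in\Lambda$, and let $B_\Lambda$ be its closure in $\cO(M_r)$. Put
\[\cS_m=H^0(V,\cB_\Lambda\otimes\omega^{am}(-D)),\qquad\cS=\widehat{\bigoplus}_{m\geq0}\cS_m.\]
The norm is defined as follows. For $f\in\cS_m$, evaluate $f/e_0^m$ at $\sigma$ and take coordinates in an orthonormal basis of $B_\Lambda$. This gives functions $f_\ell$ on $U_\infty$, and $\|f\|$ is the supremum of their sup norms. Since $\sigma$ and $e_0$ come from $\Fl$, the maps $f\mapsto f_\ell$ are Hecke equivariant, and $\T$ preserves $\cS^o$.

The algebra $Z$ acts on $\cS_m$ through its action on $B_\Lambda\otimes\omega^{am}$, and commutes with $\T$. On the underlying space $B_\Lambda$, an element of $Z$ acts by a polynomial in $m$ whose coefficients are bounded operators. So it acts boundedly on $\cS$.

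We call $g\in\cS_m$ \emph{classical} if it comes from $H^0(X_K,\cB'\otimes\omega^{am}(-D))$ for a finite-dimensional $M$-subrepresentation $B'\subseteq A_\Lambda$. Such a $g$ is a finite sum of holomorphic cusp forms with weights in $\Lambda+am\omega$.

\begin{lem}\label{mult}
Let $m,k\geq0$.
\begin{enumerate}
\item Multiplication by $s_0^k$ is an isometric isomorphism $\cS_m\to\cS_{m+k}$. If $p^n$ divides $k$, the induced map $\cS_m^o/p^n\to\cS_{m+k}^o/p^n$ commutes with $\T$.
\item The elements $s_0^{-k}g$, with $k\geq0$ and $g\in\cS_{m+k}$ classical, are dense in $\cS_m$.
\end{enumerate}
\end{lem}

\begin{proof}
On $U_\infty$ we have $s_0/e_0\equiv1\bmod p$, and hence $(s_0/e_0)^k\equiv1\bmod p^n$ if $p^n\mid k$. This gives (1).

For (2) we may take $m=0$. Write $A_\Lambda$ as an increasing union of finite-dimensional subrepresentations $B_i$, with the induced norms. The sum map $\widehat\bigoplus_iB_i\to B_\Lambda$ is surjective, it splits as a map of Banach spaces, and its kernel is integral. By \eqref{acyclic} for this kernel, every element of $\cS_0$ is a convergent sum of elements of the spaces $H^0(V,\cB_i(-D))$. Each of these is the space of sections over $V^*$ of the algebraic coherent sheaf $\pi_*(\cB_i(-D))$. As $V^*$ is a Weierstrass domain in $\{s_0\neq0\}$, the algebraic sections over $\{s_0\neq0\}$ are dense. They have the form $s_0^{-k}g$.
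\end{proof}

\begin{thm}\label{la}
The action of $\T$ on $\cS$ is locally analytic.
\end{thm}

\begin{proof}
Fix $n$. We first show that each element of $\cS_m^o/p^n$ is killed by an ideal of finite index. By Lemma \ref{mult}(2), it is represented by some $s_0^{-k}g$ with $g$ classical. Multiplying $g$ by a power of $s_0$, we may assume that $p^n\mid k$. By Lemma \ref{mult}(1), our element has the same annihilator as $g\bmod p^n$. This has finite index, because $\T g$ is a bounded submodule of a finite-dimensional space.

It remains to find one ideal that works for all elements. The algebra $\T$ acts on $\mathcal H=H^0(U_\infty\setminus D,\cO^+/p^n)$, linearly over the noetherian ring
\[A=\cO_E[(e_1/e_0)^{p^n},\dots,(e_N/e_0)^{p^n}].\]
Let $H\subseteq\mathcal H$ be the $A$-module generated by the coordinates $f_\ell$ of all $f\in\cS_m^o$, for all $m$. We claim that $H$ is finitely generated. Granting this, $H$ is generated by finitely many of the $f_\ell$. By the first paragraph, it is killed by an ideal $I\subseteq\T$ of finite index. An element of $\cS_m^o$ lies in $p^n\cS_m^o$ exactly when its coordinates vanish in $\mathcal H$. So $I$ kills $\cS^o/p^n$, as required.

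To prove the claim we may pass to a deeper level $K'$, which does not change $\mathcal H$. By Lemma \ref{approx}, we can arrange that $U_{K'}$ has a finite affinoid cover $\{Y_\alpha\}$, with sections $\sigma_\alpha\in\sigma M_{r+n}$ of $\cM_{K'}$ and sections $e_\alpha$ of $\omega^a$ such that $e_\alpha/e_0\equiv1\bmod p^n$. Replacing $\sigma,e_0$ by $\sigma_\alpha,e_\alpha$ in the definition of $f_\ell$, we see that over $Y_\alpha$ every $f_\ell$ is congruent modulo $p^n$ to an element of $\cO^+(Y_\alpha)$.

Choose a normal projective model $\mathfrak X$ of $X_{K'}$ to which the map $(s_0:\dots:s_N)$ extends, and such that the $Y_\alpha$ come from open subsets of its formal completion. Let $\mathfrak V\subseteq\mathfrak X$ be the preimage of the affine chart $\mathbb A^N\subset\mathbb P^N$ where the first coordinate is invertible. Then all the $f_\ell$ lie in the image of $H^0(\mathfrak V,\cO/p^n)\to\mathcal H$. Since $\mathfrak V\to\mathbb A^N$ is proper, this image is finite over the ring generated by the $s_j/s_0$, and hence over the ring generated by their $p^n$-th powers. In $\mathcal H$ we have $(s_j/s_0)^{p^n}=(e_j/e_0)^{p^n}$. So the image is a finite $A$-module, and so is $H$.
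\end{proof}

The next lemma is our version of the density lemma in \cite[\S4]{Pan20}.

\begin{lem}\label{dense}
Let $\Omega$ be a set of dominant weights which, for each dominant $\kappa$, contains $\kappa+m\omega$ for all large $m$. Let $\Delta\in\End(\cS)$ lie in the norm closure of the image of $\T\otimes_{\cO_E}Z$. If $\Delta$ kills all classical vectors with weights in $\Omega$, then $\Delta=0$.
\end{lem}

\begin{proof}
For $f\in\cS_m$ we have
\[\Delta f=\lim_{u\to\infty}s_0^{-p^u}\Delta(s_0^{p^u}f).\]
For $\Delta\in\T$ this is Lemma \ref{mult}(1). For $\Delta\in Z$ it holds because the action depends polynomially on $m$. It extends to sums, products and norm limits because multiplication by $s_0$ is an isometry. If $f=s_0^{-k}g$ with $g$ classical, then $s_0^{p^u}f$ is classical with weights in $\Omega$ for $u$ large. Hence $\Delta f=0$, and we conclude by Lemma \ref{mult}(2).
\end{proof}

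\section{Hodge-Tate-Sen weights}\label{HTS}
Fix a number field $F$, a place $v\mid p$ and an embedding $\tau:F_v\to E$. To a continuous representation $\rho:G_{F_v}\to\GL_n(\Qb)$, Fontaine \cite{Fon04} attaches a differential module $D^+_{\mathrm{dif}}(\rho)$. Extend $\tau$ to an embedding $F_v(\mu_{p^\infty})\to\Qb$; the choice does not matter. Specializing along it gives a free $\Qb[[t]]$-module $\bD(\rho)$ of rank $n$, with a $\Qb$-linear operator $\nabla$ such that $\nabla(tx)=t(\nabla+1)x$. The functor $\bD$ is exact.

The \emph{$\tau$-Hodge-Tate-Sen weights} of $\rho$ are the eigenvalues of $-\nabla$ on $\bD(\rho)/t$, so the cyclotomic character has weight $-1$. If $\rho$ is de Rham with $\tau$-weights $h_1,\dots,h_n$, then $\bD(\rho)$ has a basis $v_i$ with $\nabla v_i=-h_iv_i$. If the $\tau$-weights are integers, the generalized kernel of $\nabla$ on $\bD(\rho)[1/t]$ has dimension $n$, and the restriction $\Theta_\tau$ of $\nabla$ to it is the \emph{Fontaine operator}. A representation with integral weights is de Rham if and only if $\Theta_\tau=0$ for all $\tau$.

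Suppose that we are given
\begin{itemize}
\item monic polynomials $P_w(X)$ of degree $n$ over the spherical Hecke algebra, for $w$ in a density one set of places of $F$ not above $S$;
\item affine functions $h_1,\dots,h_n$ on $\mathfrak t^*$ with rational coefficients, permuted by the dot action of the Weyl group of $M$.
\end{itemize}
From now on $\T$ is the $\cO_E$-algebra generated by the coefficients of the $P_w$. A continuous semi-simple representation $\rho_\lambda:G_{F,S}\to\GL_n(\Qb)$ is \emph{associated} to $\lambda:\T\to\Qb$ if $\mathrm{Frob}_w$ has characteristic polynomial $\lambda(P_w)$ for all these $w$. Our hypothesis concerns only classical forms.

\begin{itemize}
\item[(G)] For each $K_p$, each dominant $\kappa$ and all sufficiently large $m$, every system of eigenvalues in $H^0(X_K,\cV_{\kappa+m\omega}(-D))$ has an associated representation, which is de Rham at $v$ with $\tau$-Hodge-Tate weights $h_i(\kappa+m\omega)$.
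\end{itemize}

We put $i$ and $i'$ in the same \emph{block} if $h_i-h_{i'}$ is invariant under translation by the character group $X^*(M)$.

\begin{thm}\label{main}
Assume {\rm(G)}. Let $\lambda$ be the system of eigenvalues of an overconvergent eigenclass whose weight $B$ has infinitesimal character $\nu$. Then $\rho_\lambda$ exists and has the following properties.
\begin{enumerate}
\item Its $\tau$-Hodge-Tate-Sen weights are $h_1(\nu),\dots,h_n(\nu)$.
\item Suppose that $B=L_\kappa\otimes\chi$ for an analytic character $\chi$ of $M^0$, and take $\nu=\kappa+d\chi$. Let $\alpha\in\Qb$ and $l\geq1$. In each block count the $i$ with $h_i(\nu)\in\{\alpha,\alpha+1,\dots,\alpha+l-1\}$, and let $n_1\geq n_2\geq\cdots$ be the resulting numbers, followed by zeros. Then for all $j\geq1$,
\[\dim\ker\left((\nabla+\alpha)^j\mid\bD(\rho_\lambda)/t^l\right)\geq n_1+\dots+n_j.\]
\end{enumerate}
\end{thm}

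For an algebraic weight, the $h_i(\kappa)$ are integers by (G). Choose $\alpha\in\Z$ and $l$ so that all of them are counted. Multiplication by $t^\alpha$ then identifies $\nabla+\alpha$, on its generalized kernel in $\bD(\rho_\lambda)/t^l$, with $\Theta_\tau$. So Theorem \ref{main} contains Theorem \ref{intro}.

The proof uses a lemma on families, which we establish afterwards.

\begin{lem}\label{closed}
Let $\cR$ be a reduced affinoid $E$-algebra with a continuous $n$-dimensional pseudo-representation $G_{F,S}\to\cR$. Write $\rho_y$ for the semi-simple representation at a point $y:\cR\to\Qb$. Fix $Q\in\cR[X]$ and integers $l\geq1$, $e\geq 0$. If one of the following conditions holds for a Zariski dense set of points $y$, it holds for all $y$.
\begin{enumerate}
\item The characteristic polynomial of $\nabla$ on $\bD(\rho_y)/t$ is $y(Q)$.
\item The kernel of $y(Q)(\nabla)$ on $\bD(\rho_y)/t^l$ has dimension at least $e$.
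\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}]
A non-cuspidal eigenform has non-zero restriction to some standard subset, so Lemma \ref{avoid} reduces us to a class in $H^i(U_{K,C},\cB(-D))$. Cover $U$ by finitely many standard subsets over which $W$ has a section, and let $U_J$ run through their non-empty intersections. Choose $r$ such that $M_r\subseteq M^0$ and $B$ is integral.

For (1), let $\Lambda$ be the set of all dominant weights, so that $B_\Lambda=\cO(M_r)$. For (2), let $\Lambda=\kappa+X^*(M)$. For $r$ large, $\chi|_{M_r}$ has the form $\prod_j\exp(c_j\log\xi_j)$ with $\xi_j\in X^*(M)$ and $c_j\in E$, and is a uniform limit of polynomials in the $\xi_j$. So in both cases the matrix coefficients of $B$ lie in $B_\Lambda$.

Fix $K_p$ so small that Section \ref{LA} applies to every $U_J$. Let $\cS$ now denote the direct sum over $J$ of the spaces constructed there. Theorem \ref{la} and Lemma \ref{dense} hold for this finite sum. Let $\Omega$ be the set of weights for which the conclusion of (G) holds at level $K$. Let $\mathcal C$ be the set of characters of $\T\otimes Z$ occurring on classical vectors of $\cS\otimes_E\Qb$ with weight in $\Omega$. The spherical Hecke algebra acts semi-simply on cusp forms. So by Lemma \ref{dense}, an operator in the norm closure of $\T\otimes Z$ is zero as soon as its eigenvalue at each point of $\mathcal C$ is zero.

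\emph{Step 1: an affinoid Hecke algebra.} Let $\widehat\T$ be the norm closure of the image of $\T$ in $\End(\cS)$. It is profinite by Theorem \ref{la}. The kernel $I$ of $\widehat\T\to\End(\cS^o/p)$ is open and topologically nilpotent, so $\widehat\T$ is a finite product of local rings. The map $\widehat\T\to\prod_{\mathcal C}\Qb$ is a continuous injection, hence a closed embedding. By (G) and Chebotarev's theorem, the representations at the points of $\mathcal C$ glue to a continuous determinant of $G_{F,S}$ with values in $\widehat\T$, for which $\mathrm{Frob}_w$ has characteristic polynomial $P_w$ \cite[Example 2.32]{Che14}. The coefficients of the $P_w$ generate $\widehat\T$ topologically. So each local factor of $\widehat\T$ is a quotient of a universal deformation ring of determinants of $G_{F,S}$, and is noetherian \cite[Proposition E]{Che14}.

Let $x_1,\dots,x_g$ generate $I$. Then $\widehat\T$ is finite over $\cO_E[[x_1,\dots,x_g]]$, and the $x_i/p$ preserve $\cS^o$. Let $z_1,\dots,z_s$ be generators of $Z$, scaled so as to preserve $\cS^o$. The affinoid algebra
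\[\widehat\T\otimes_{\cO_E[[x_1,\dots,x_g]]}E\langle x_1/p,\dots,x_g/p,z_1,\dots,z_s\rangle\]
acts continuously on $\cS$. Let $\cR$ be its quotient by the kernel of the action. The map $\widehat\T\to\cR$ is continuous, and $\T\otimes Z$ has dense image in $\cR$. Therefore $\cR$ is reduced, it carries a continuous determinant of $G_{F,S}$, and $\mathcal C$ is a Zariski dense set of points of $\cR$.

\emph{Step 2: the eigenclass is a point of $\cR$.} The orbit map $b\mapsto(\gamma\mapsto\gamma b)$ is an isometric embedding $B\to B_\Lambda\hot B$. It is $M_r$-equivariant when $M_r$ acts only on the first factor of the target. It induces closed $\T\otimes Z$-equivariant embeddings
\[H^0(U_{J,K},\cB(-D))\hookrightarrow H^0(U_{J,K},\cB_\Lambda(-D))\hot B.\]
The algebra $\cR$ acts on the right hand side. By density it preserves the left hand side and commutes with the restriction maps. By \eqref{acyclic}, these spaces form a \v Cech complex which, after applying $\hot C$, computes $H^*(U_{K,C},\cB(-D))$ with its Hecke action. So $\cR\hot C$ acts on this cohomology. We do not need the cohomology to be Hausdorff.

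The algebra $\T\otimes Z$ acts on our class by the character $y=\lambda\otimes\nu$. For $x\in\T\otimes Z$, the element $x-y(x)$ kills the class, so it is not invertible in $\cR\hot C$. Thus $|y(x)|\leq\|x\|_\cR$, and $y$ extends continuously to $\cR$. Affinoid generators of $\cR$ can be chosen in any dense subalgebra, so $y(\cR)$ is a finite extension of $E$. We put $\rho_\lambda=\rho_y$.

\emph{Step 3: proof of (1).} By the Harish-Chandra isomorphism, there is $Q\in Z[X]$ whose value at every infinitesimal character $\nu'$ is $\prod_i(X+h_i(\nu'))$. By (G), condition (1) of Lemma \ref{closed} holds on $\mathcal C$. Hence it holds at $y$.

\emph{Step 4: proof of (2).} The affine space $\mathfrak a=\kappa+X^*(M)\otimes\Qb$ contains $\nu$ and the weights of all points of $\mathcal C$. Restriction to the centre of $\mathrm{Lie}\,M$ is injective on $\mathfrak a$. So there are $H_i\in Z$ with value $h_i(\nu')$ at every $\nu'\in\mathfrak a$.

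Take $j$ blocks giving the numbers $n_1,\dots,n_j$, which we may assume to be positive. For each counted index $i$ in these blocks, write $h_i(\nu)=\alpha+u_i$ with $0\leq u_i<l$. The function $h_i-u_i$ on $\mathfrak a$ depends only on the block of $i$. Choose one counted index in each of the $j$ blocks, and let $Q$ be the product of the corresponding factors $X+H_i-u_i$.

At a point of $\mathcal C$ of weight $\nu'$, the module $\bD$ has a basis $v_i$ with $\nabla v_i=-h_i(\nu')v_i$. For each counted index $i$ in our blocks, the vector $t^{u_i}v_i$ is killed by $\nabla+h_i(\nu')-u_i$, and hence by $Q(\nabla)$. These $n_1+\dots+n_j$ vectors are linearly independent modulo $t^l$. By Lemma \ref{closed}(2), the kernel of $y(Q)(\nabla)$ on $\bD(\rho_y)/t^l$ has dimension at least $n_1+\dots+n_j$. Since $y(Q)=(X+\alpha)^j$, this is the assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{closed}]
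We may assume that $\cR$ is a domain. By \cite[Lemma 7.8.11]{BC09}, there are an irreducible reduced rigid space $Y$, a proper, surjective and generically finite map $Y\to\Spm\cR$, and a vector bundle of rank $n$ on $Y$ with a continuous action of $G_{F,S}$, with the following property. Its fibers above $y$ have semi-simplification $\rho_y$, and they are semi-simple for $y$ in a dense Zariski open subset.

Over a sufficiently small affinoid $\Spm A\subseteq Y$ and for $k$ large, this family has a module $D^+_{\mathrm{dif}}$ which is finite projective over $(A\otimes_{\Q_p}F_v(\mu_{p^k}))[[t]]$, carries the operator $\nabla$, and commutes with specialization \cite[\S5]{BC08}. Modulo $t^l$ it is a finite projective $A$-module. Therefore the points whose fiber satisfies the given condition form a closed analytic subset $Y'\subseteq Y$. The image of $Y'$ in $\Spm\cR$ is closed by properness and contains a Zariski dense set. So $\dim Y'=\dim Y$, and $Y'=Y$. Finally, $\bD$ is exact, and the dimension of a kernel can only increase on passing to an associated graded space. Hence both conditions are inherited by the semi-simplification.
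\end{proof}

\section{Hilbert, Siegel and unitary eigenforms}\label{examples}
Hypothesis (G) is known at every $v\mid p$ and every $\tau$, after enlarging $S$, in the following cases.
\begin{itemize}
\item $G=\mathrm{Res}_{F/\Q}\GL_2$ with $F$ totally real. Here $n=2$, and in weight $((k_\tau),w)$ the $h_i$ are $\frac{w-k_\tau}{2}$ and $\frac{w+k_\tau}{2}-1$ \cite{BR93}.
\item $G=\mathrm{GSp}_{2g}$ and $F=\Q$, with the standard Hecke polynomials. Here $n=2g+1$, and in weight $(k_1,\dots,k_g)$ the $h_i$ are $0$ and $\pm(k_i-i)$. This follows from Arthur's classification \cite{Art13} and from \cite{CH13}, cf. \cite[\S5.1]{Sch15}. The blocks have sizes $g,g,1$.
\item $G$ is the unitary similitude group of an $n$-dimensional hermitian space over a CM field $F$ containing an imaginary quadratic field. Let $(a_\tau,b_\tau)$ be the signature at $\tau$. In suitable coordinates $(k_{\tau,1},\dots,k_{\tau,n})$ on the weights of $\GL_{a_\tau}\times\GL_{b_\tau}$, the $h_i$ are $k_{\tau,i}+n-i$. This follows from Shin's base change \cite[Appendix]{Gol14} and from \cite{CH13}. The blocks have sizes $a_\tau,b_\tau$.
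\end{itemize}
We use the same letters for the coordinates of an infinitesimal character, which lie in $\Qb$. Theorem \ref{main} now reads as follows.

\begin{cor}\label{cor}
Let $\rho$ be the representation associated to an overconvergent eigenclass on one of these groups, whose weight has an infinitesimal character.
\begin{enumerate}
\item In the Hilbert case, the $\tau$-Hodge-Tate-Sen weights of $\rho$ are $\frac{w-k_\tau}{2}$ and $\frac{w+k_\tau}{2}-1$.
\item In the Siegel case, they are $0,\pm(k_1-1),\dots,\pm(k_g-g)$. If the weight is algebraic, then $\Theta^3=0$ and $\rank\Theta^2\leq1$.
\item In the unitary case, they are the $k_{\tau,i}+n-i$. If the weight is algebraic, then $\Theta_\tau^2=0$ and $\rank\Theta_\tau\leq\min(a_\tau,b_\tau)$.
\end{enumerate}
\end{cor}

The main theorem of \cite{Pan20} is the case $F=\Q$, $w=k\in\Z$ of (1), in degree zero.

\begin{rem}\label{sym}
The bounds on $\Theta$ do not follow from the knowledge of the weights. Let $f$ be a non-classical overconvergent modular eigenform of finite slope and integral weight $k\geq2$, with $\rho_f$ irreducible. Then $\rho_f$ is not de Rham \cite{Kis03,Jia23}, so its Fontaine operator is non-zero. The representation $\Sym^4\rho_f\otimes(\det\rho_f)^{-2}$ has Hodge-Tate-Sen weights $0,\pm(k-1),\pm(2k-2)$, which are those of the algebraic weight $(2k-1,k+1)$ of $\mathrm{GSp}_4$. But it has $\Theta^4\neq0$. By Corollary \ref{cor}(2), it is not associated to any overconvergent Siegel eigenclass of algebraic weight.
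\end{rem}

\begin{thebibliography}{DLLZ23}
\bibitem[AIP15]{AIP15} F. Andreatta, A. Iovita, V. Pilloni, \emph{$p$-adic families of Siegel modular cuspforms}, Ann. of Math. 181 (2015).
\bibitem[Art13]{Art13} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloquium Publications 61 (2013).
\bibitem[BC08]{BC08} L. Berger, P. Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).
\bibitem[BC09]{BC09} J. Bella\"iche, G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem[Bha20]{Bha20} B. Bhatt, \emph{Cohen-Macaulayness of absolute integral closures}, arXiv:2008.08070.
\bibitem[BP21]{BP21} G. Boxer, V. Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.
\bibitem[BR93]{BR93} D. Blasius, J. Rogawski, \emph{Motives for Hilbert modular forms}, Invent. Math. 114 (1993).
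\bibitem[CH13]{CH13} G. Chenevier, M. Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. 1 (2013).
\bibitem[Che14]{Che14} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in Automorphic forms and Galois representations, Vol. 1 (2014).
\bibitem[CS17]{CS17} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem[DLLZ23]{DLLZ23} H. Diao, K.-W. Lan, R. Liu, X. Zhu, \emph{Logarithmic Riemann-Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).
\bibitem[DPS20]{DPS20} G. Dospinescu, V. Pa\v{s}k\=unas, B. Schraen, \emph{Infinitesimal characters in arithmetic families of automorphic forms}, arXiv:2012.01041.
\bibitem[Fon04]{Fon04} J.-M. Fontaine, \emph{Arithm\'etique des repr\'esentations galoisiennes $p$-adiques}, Ast\'erisque 295 (2004).
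\bibitem[Gol14]{Gol14} W. Goldring, \emph{Galois representations associated to holomorphic limits of discrete series}, with an appendix by S. W. Shin, Compos. Math. 150 (2014).
\bibitem[How20]{How20} S. Howe, \emph{Overconvergent modular forms are highest weight vectors in the Hodge-Tate weight zero part of completed cohomology}, arXiv:2008.08029.
\bibitem[IM26]{IM26} J. Ivan\v{c}i\'c, V. McDonald, \emph{Infinitesimal characters for the completed cohomology of $\GL_n$ over CM fields}, arXiv:2605.03519.
\bibitem[Jia23]{Jia23} Y. Jiang, \emph{Theta operator equals Fontaine operator on modular curves}, arXiv:2310.14243.
\bibitem[JP26]{JP26} Y. Jiang, L. Pan, \emph{Plectic Lie algebra action on Hilbert modular varieties}, arXiv:2609.34465.
\bibitem[Kis03]{Kis03} M. Kisin, \emph{Overconvergent modular forms and the Fontaine-Mazur conjecture}, Invent. Math. 153 (2003).
\bibitem[LP26]{LP26} K.-W. Lan, L. Pan, \emph{Some vanishing results for the rational completed cohomology of Shimura varieties}, arXiv:2603.27932.
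\bibitem[Mum77]{Mum77} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).
\bibitem[Pan20]{Pan20} L. Pan, \emph{A note on some $p$-adic analytic Hecke actions}, arXiv preprint, December 2020.
\bibitem[Pan22]{Pan22} L. Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).
\bibitem[Par26]{Par26} A. Partofard, \emph{Perfectoidness of proper Shimura varieties with limpid integral models}, arXiv:2609.33808.
\bibitem[RC22]{RC22} J. E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.
\bibitem[Sch13]{Sch13} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).
\bibitem[Sch15]{Sch15} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[Sha18]{Sha18} S. Shah, \emph{Interpolating Hodge-Tate and de Rham periods}, Res. Math. Sci. 5 (2018).
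\bibitem[Tat67]{Tat67} J. Tate, \emph{$p$-divisible groups}, in Proceedings of a Conference on Local Fields, Springer (1967).
\bibitem[Wit21]{Wit21} J. Witaszek, \emph{Relative semiampleness in mixed characteristic}, arXiv:2106.06088.
\bibitem[Zav21]{Zav21} B. Zavyalov, \emph{Almost coherent modules and almost coherent sheaves}, arXiv:2110.10773.
\end{thebibliography}

\end{document}
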